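\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}\title{On the Hammer--Son Law for Bosons in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the binding energies $B_N$ of $N$ bosons in the plane, interacting through a weak attractive pair potential of finite range, grow geometrically. The ratio $B_{N+1}/B_N$ tends to $\exp(8\pi/\|Q\|_2^2)\approx 8.567$, where $Q$ is the Townes profile. This was predicted by Hammer and Son in 2004. The law holds uniformly up to a critical particle number, which we determine to leading order.
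\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We obtain two results on weakly attracting bosons in the plane. The main one is the geometric law of Hammer and Son for their binding energies. It rests on the second, a tunneling estimate with sharp constant for a system in which the number of potential wells tends to infinity. The two are connected by an adiabatic inequality that compares $N-1$, $N$ and $N+1$ particles at three different coupling constants. This inequality has no error term and needs no information on the ground state.

In dimension two an arbitrarily weak attraction binds two particles, with a binding energy $B_2$ that is exponentially small in the inverse coupling \cite{Simon}. The pair is then much larger than the range of the force, and the binding energies $B_N$ of larger clusters, in units of $B_2$, do not depend on the potential. Numerically, $B_3\approx16.52\,B_2$ and $B_4\approx197.3\,B_2$ \cite{BT,HS,PHM}. Hammer and Son \cite{HS} argued that for large $N$, below a critical value at which the cluster has shrunk to the range of the force,
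\begin{equation}\label{eq:HS}
\frac{B_{N+1}}{B_N}\longrightarrow e^{8\pi/a_*}\approx 8.567 .
\end{equation}
Here $a_*\approx11.70$ is the mass of the Townes soliton. Their argument inserts a scale-dependent coupling into the cubic Schr\"odinger functional. Exponential growth of $B_N$ had been predicted earlier by Rajeev \cite{Rajeev}. Computations with up to $26$ particles support \eqref{eq:HS} \cite{BP}, and a Bogoliubov calculation of the next order is given in \cite{Petrov}. Townes solitons have been observed in planar Bose gases \cite{CH,BH}.

On the mathematical side, Dell'Antonio, Figari and Teta \cite{DFT} constructed the $N$-particle Hamiltonian with point interactions that describes the limit of weak coupling; see also \cite{DR}. Norm resolvent convergence to this operator was proved in \cite{GQT,GH}. Hence $b_N=\lim B_N/B_2$ exists for each fixed $N$, and these works give $\log b_N\le CN^2$. The same operator governs the moments of the critical stochastic heat flow \cite{CSZ}. For these moments Ganguly and Nam \cite{GN} proved a doubly exponential lower bound, which corresponds to $\log b_N\ge cN$. These are the best bounds known to us. A related line of work concerns the stability of attractive planar gases with coupling of order $1/N$. Stability is known for potentials whose range shrinks polynomially \cite{LNR,NR} or subexponentially \cite{JV} in $N$.

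In this paper we prove \eqref{eq:HS}. For a potential of coupling $g$ it holds whenever $N\to\infty$ and $N<a_*/g-g^{-3/4}-1$, and the number $a_*/g$ cannot be increased to leading order. As a consequence we find the exact exponential scale at which the stability just mentioned is lost.

The mechanism is a conspiracy of potential wells in the sense of Klaus and Simon \cite{KS}. Our approach resembles the proof by Rau and Schulz \cite{RS} of an Efimov effect for four planar particles, which builds on Tamura \cite{Tamura}. That proof has two steps. First, a state for two critical wells is built from Green functions of $-\Delta+\lambda$ centered at the wells. The large terms in its energy cancel, and a logarithm attached to each well competes with the tunneling between them. Second, this state is normalized for each value of a slow variable and multiplied by an amplitude in that variable.

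Both steps have counterparts here. The wells are neighborhoods of the $\binom N2$ planes $x_i=x_j$. Each is almost critical, because the free Laplacian on $\R^2$ has a virtual level. The logarithm attached to one well is $(8\pi)^{-1}\log(B_N/B_2)$, and we show that the tunneling to all the other wells amounts to $N/a_*+o(N)$. This gives $\log b_N$ to leading order, which is not enough for \eqref{eq:HS}. To control consecutive ratios we apply an adiabatic factorization with one particle as the fast variable, and then use its normalized state \emph{twice}.

The reduced functional below is the one of \cite{DFT,DR}, and our test function is a mean-field ansatz in the spirit of \cite{Rajeev}. Lemma~\ref{lem:LL} uses the device of L\'evy-Leblond \cite{LL} of treating some particles as a static source; see also \cite{LY}. The new ingredients are the sharp upper bound on the tunneling, the uniformity in $N$, and the three-coupling inequality. We do not prove the predictions of \cite{HS} on the size and shape of the cluster, nor the convergence of $b_Ne^{-8\pi N/a_*}$.

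\subsection{Structure of the Paper}
Section~\ref{sec:prelim} introduces the operators and the tunneling functional. Section~\ref{sec:main} states the main theorem and derives it from Lemmas~\ref{lem:tunnel}, \ref{lem:reduction} and \ref{lem:adiabatic}. These are proved in Sections~\ref{sec:tunnel}, \ref{sec:reduction} and \ref{sec:adiabatic}, respectively. Section~\ref{sec:aux} contains two auxiliary inequalities, and Appendix~\ref{app} the expansion of the two-particle Green function.

\section{Preliminaries}\label{sec:prelim}

Throughout, $w\in L^\infty(\R^2)$ is nonnegative, even and compactly supported, with $\int w=1$. For $g>0$ we consider
\[
H_N(g)=-\Delta-gW,\qquad W=\sum_{i<j}w(x_i-x_j),
\]
on the symmetric functions in $L^2((\R^2)^N)$. The binding energy is
\[
B_N(g)=-\inf\sigma(H_N(g)).
\]
It is unchanged if the center of mass is removed. Constants $C$ do not depend on $N$, $g$ or $\lambda$, and the Fourier transform is unitary.

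\begin{remark}\label{rem:sym}
The bound $\langle\Psi,H_N(g)\Psi\rangle\ge-B_N(g)\|\Psi\|^2$ holds for all $\Psi\in H^1$, symmetric or not. Indeed, the square root of the symmetrization of $|\Psi|^2$ has the same norm and potential energy as $\Psi$, and no larger kinetic energy.
\end{remark}

Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^3$ in $\R^2$, and put $a_*=\|Q\|_2^2$. It is a Schwartz function with $\|\nabla Q\|_2^2=a_*$ and $\|Q\|_4^4=2a_*$. Weinstein \cite{Weinstein} proved that
\begin{equation}\label{eq:GN}
\|\phi\|_4^4\le\frac{2}{a_*}\|\nabla\phi\|_2^2\,\|\phi\|_2^2,\qquad\phi\in H^1(\R^2).
\end{equation}

For $\lambda>0$ let $G_\lambda=(-\Delta+\lambda)^{-1}$, and let $\kappa_N(\lambda)$ be the norm of $G_\lambda^{1/2}WG_\lambda^{1/2}$ on symmetric functions. The Birman--Schwinger principle reads
\begin{equation}\label{eq:BS}
B_N(g)\le\lambda\quad\Longleftrightarrow\quad g\,\kappa_N(\lambda)\le1 .
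\end{equation}

\subsection{Pair Coordinates}
Let $p=(p_1,\dots,p_N)$ be the momenta. For a pair $\alpha=(ij)$ put
\[
P_\alpha=p_i+p_j,\qquad k_\alpha=\tfrac12(p_i-p_j),\qquad Z_\alpha=(p_l)_{l\ne i,j}.
\]
The map $p\mapsto(P_\alpha,k_\alpha,Z_\alpha)$ preserves Lebesgue measure. With $h(P,Z)=\frac12|P|^2+|Z|^2$ and $h_\alpha=h(P_\alpha,Z_\alpha)$ we have $|p|^2=2|k_\alpha|^2+h_\alpha$.

\begin{definition}[Tunneling Functional]
Let $\cA_N$ be the set of nonnegative functions $\eta(P;Z)$ in $L^2(\R^2\times(\R^2)^{N-2})$ that are symmetric in the $N-2$ components of $Z$. Write $\eta_\alpha(p)=\eta(P_\alpha;Z_\alpha)$. For $\lambda\ge0$ define
\[
\cT_\lambda[\eta]=\frac1{4\pi^2}\sum_{\alpha\ne(12)}\int\frac{\eta_{12}\,\eta_\alpha}{\lambda+|p|^2}\,dp,
\qquad
\cE[\eta]=\cT_1[\eta]-\frac1{8\pi}\int\log(1+h)\,\eta^2 .
\]
Let $\mu_N$ and $\sigma_N$ be the suprema of $\cE$ and of $\cT_0$ over all $\eta\in\cA_N$ with $\|\eta\|=1$. Finally, put
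\[
b_N=e^{8\pi\mu_N}.
\]
\end{definition}

These numbers do not involve $w$. Clearly $\mu_N\le\sigma_N$ and $\mu_2=0$. We abbreviate
\[
\theta=\frac{8\pi}{a_*},\qquad r_N=N^{2/3}(\log N)^{1/3}.
\]

\section{Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Assume the setting of Section~\ref{sec:prelim}.
\begin{enumerate}
\item[(i)] As $g\to0$,
\[
\frac{B_N(g)}{b_N\,B_2(g)}\longrightarrow1\qquad\text{uniformly for }\ 2\le N\le\frac{a_*}{g}-g^{-3/4}.
\]
\item[(ii)] For all $N\ge2$ we have $-\log N-C\le\log b_N-\theta N\le Cr_N$.
\item[(iii)] For all $N\ge2$,
\[
\Big|\frac{b_{N+1}}{b_N}-e^{\theta}\Big|\le C\Big(\frac{\log N}{N}\Big)^{1/6}.
\]
\end{enumerate}
In particular, $B_{N+1}(g)/B_N(g)\to e^{8\pi/a_*}$ along every sequence with $g\to0$, $N\to\infty$ and $N+1\le a_*/g-g^{-3/4}$.
\end{theorem}

\begin{remark}
The range in (i) is optimal to leading order. Let $N=a_*/g+D$ with $D\ge g^{-3/4}$ and $g$ small. Then (ii) and \eqref{eq:BN} below give $b_NB_2(g)\ge e^{D}$, whereas $B_N(g)\le gN^2\|w\|_\infty\le CD^{8/3}$.
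\end{remark}

\begin{remark}
By the norm resolvent convergence in \cite{GQT,GH}, the $N$-boson Hamiltonian with point interactions and two-particle energy $-B$ has ground state energy $-b_NB$. Its semigroup therefore has norm $\exp(tBb_N)$. The limiting $N$-th moments of the stochastic heat equation in \cite{GQT} are matrix elements of this semigroup. So (ii) replaces the upper bound $\exp(t\,e^{CN^2})$ on their growth by $\exp(t\,e^{\theta N+o(N)})$.
\end{remark}

The proof has three steps. \textbf{Step 1} evaluates the tunneling between the wells for large $N$. \textbf{Step 2} shows that $\mu_N$ determines the spectrum of $H_N(g)$ at weak coupling, uniformly in $N$. \textbf{Step 3} compares neighboring particle numbers. Each step is expressed by one lemma.

\begin{lemma}[Tunneling Between Many Wells]\label{lem:tunnel}
For all $N\ge2$,
\[
\frac N{a_*}-\frac{\log N}{8\pi}-C\le\mu_N\le\sigma_N\le\frac N{a_*}+Cr_N .
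\]
\end{lemma}

The proof is given in Section~\ref{sec:tunnel}.

\begin{lemma}[Weak Coupling]\label{lem:reduction}
There is a constant $c_w$ such that, as $\ell=\log(1/\lambda)\to\infty$,
\[
\kappa_N(\lambda)=\frac{\ell}{8\pi}+c_w+\mu_N+o(1)\qquad\text{uniformly for }2\le N\le\ell^{7/5}.
\]
\end{lemma}

The proof is given in Section~\ref{sec:reduction}.

\begin{lemma}[Adiabatic Inequality]\label{lem:adiabatic}
Let $N\ge3$, and let $g,g_-,g_+>0$ satisfy $(N-2)g_-+(N+2)g_+=2Ng$. Then
\[
B_{N-1}(g_-)+B_{N+1}(g_+)\ge2B_N(g).
\]
\end{lemma}

The proof is given in Section~\ref{sec:adiabatic}. We first show how the three lemmas combine.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement (ii) is contained in Lemma~\ref{lem:tunnel}.

For (i), fix $\eps\in(0,1)$ and define
\[
\lambda_\pm=\exp\big(8\pi(c_w+\mu_N-g^{-1}\pm\eps)\big),\qquad\ell_\pm=\log(1/\lambda_\pm).
\]
In the stated range of $N$ we have $r_N=o(g^{-3/4})$. Since $\theta>2$, Lemma~\ref{lem:tunnel} gives $\ell_\pm\ge g^{-3/4}$ for small $g$. Hence $N\le a_*\ell_\pm^{4/3}\le\ell_\pm^{7/5}$, and Lemma~\ref{lem:reduction} yields $\kappa_N(\lambda_\pm)=g^{-1}\mp\eps+o(1)$. By \eqref{eq:BS} we get $\lambda_-<B_N(g)\le\lambda_+$ for small $g$. As $\eps$ is arbitrary,
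\begin{equation}\label{eq:BN}
B_N(g)=e^{8\pi(c_w-1/g)}\,b_N\,(1+o(1))
\end{equation}
uniformly in this range. Since $b_2=1$, this proves (i).

For (iii), fix $N\ge3$ and $t\in\R$, and apply Lemma~\ref{lem:adiabatic} with
\[
g_-=g+\frac{(N+2)t}{8\pi}\,g^2,\qquad g_+=g-\frac{(N-2)t}{8\pi}\,g^2 .
\]
We have $8\pi/g_-=8\pi/g-(N+2)t+O(g)$ and $8\pi/g_+=8\pi/g+(N-2)t+O(g)$. Letting $g\to0$ and using \eqref{eq:BN}, we obtain
\[
e^{(N+2)t}\,b_{N-1}+e^{-(N-2)t}\,b_{N+1}\ge2b_N .
\]
Put $\delta_N=\log(b_{N+1}/b_N)$ and choose $t=\delta_{N-1}/(N+2)$. The first term then equals $b_N$, and so
\[
(N+2)\,\delta_N\ge(N-2)\,\delta_{N-1}.
\]
In other words, $d_N\delta_N$ is nondecreasing, where $d_N=(N-1)N(N+1)(N+2)$.

A classical Tauberian argument finishes the proof. Let $N$ be large and $m=\lceil\sqrt{Nr_N}\,\rceil$, so that $m=o(N)$. For $|j-N|\le m$ we have $d_N/d_j=1+O(m/N)$. Monotonicity and (ii) give
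\begin{align*}
\theta m+O(r_N)&=\sum_{j=N}^{N+m-1}\delta_j\ \ge\ m\,\delta_N\big(1+O(m/N)\big),\\
\theta m+O(r_N)&=\sum_{j=N-m}^{N-1}\delta_j\ \le\ m\,\delta_N\big(1+O(m/N)\big).
\end{align*}
Thus $\delta_N-\theta=O(r_N/m+m/N)=O(\sqrt{r_N/N})$, which is (iii).
\end{proof}

\begin{corollary}[Threshold of Stability]
Let $0<a<a_*$ and $\tau\ge0$, and put $R=e^{-\tau N}$. Let $E_N$ be the bottom of the spectrum of
\[
-\Delta-\frac aN\sum_{i<j}R^{-2}\,w\Big(\frac{x_i-x_j}{R}\Big).
\]
Then $N^{-1}\log|E_N|\to2\tau-8\pi(a^{-1}-a_*^{-1})$. In particular, $E_N\to0$ if $\tau<4\pi(a^{-1}-a_*^{-1})$, and $E_N\to-\infty$ exponentially fast if $\tau$ is larger than this value.
\end{corollary}

\begin{proof}
By scaling, $E_N=-R^{-2}B_N(a/N)$. Now use \eqref{eq:BN} and Theorem~\ref{thm:main}(ii).
\end{proof}

\section{Adiabatic Duplication of a Particle}\label{sec:adiabatic}

In this section we prove Lemma~\ref{lem:adiabatic}. We regard the last particle as fast and the others as slow, and factorize the wave function; a similar factorization appears in \cite[Section~4]{RS}. The adiabatic correction is not estimated. It occurs once for $N$ particles, twice for $N+1$ and not at all for $N-1$, and so it cancels.

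\begin{proof}[Proof of Lemma~\ref{lem:adiabatic}]
Let $\Psi$ be a normalized multiple of $(\Psi_0^2+\eps\Gamma^2)^{1/2}$. Here $\Psi_0\in C_c^\infty((\R^2)^N)$ is real and symmetric, $\Gamma$ is the standard Gaussian and $\eps>0$. We have
\[
\big|\nabla(\Psi_0^2+\eps\Gamma^2)^{1/2}\big|^2\le|\nabla\Psi_0|^2+\eps|\nabla\Gamma|^2 ,
\]
so the infimum of $\langle\Psi,H_N(g)\Psi\rangle$ over such $\Psi$ is $-B_N(g)$.

Write $X=(x_1,\dots,x_{N-1})$ and define the smooth positive functions
\[
u(X)=\Big(\int\Psi(X,x)^2dx\Big)^{1/2},\qquad\Phi(X,x)=\frac{\Psi(X,x)}{u(X)} .
\]
The trial states for $N-1$ and $N+1$ particles are $u$ and
\[
\Psi^+(X,x,y)=u(X)\,\Phi(X,x)\,\Phi(X,y).
\]
Both are normalized, because $\int\Phi(X,x)^2dx=1$ for every $X$. Differentiating this relation gives $\int\Phi\,\nabla_X\Phi\,dx=0$, so all cross terms in the kinetic energies vanish. With
\[
I=\int u(X)^2\big(|\nabla_X\Phi|^2+|\nabla_x\Phi|^2\big)\,dx\,dX
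\]
we find $\|\nabla\Psi\|^2=\|\nabla u\|^2+I$ and $\|\nabla\Psi^+\|^2=\|\nabla u\|^2+2I$. Hence
\begin{equation}\label{eq:kinetic}
\|\nabla u\|^2+\|\nabla\Psi^+\|^2=2\|\nabla\Psi\|^2 .
\end{equation}

Let $\omega=\langle\Psi,w(x_1-x_2)\Psi\rangle$ and $V=\binom N2\omega$. In the state $u$ every pair potential has expectation $\omega$. The same is true in $\Psi^+$ for every pair except $(x,y)$, whose contribution is nonnegative. Therefore
\begin{align*}
\langle u,Wu\rangle&=\binom{N-1}2\omega=\frac{N-2}N\,V,\\
\langle\Psi^+,W\Psi^+\rangle&\ge\Big[\binom{N+1}2-1\Big]\omega=\frac{N+2}N\,V .
\end{align*}
Together with \eqref{eq:kinetic}, Remark~\ref{rem:sym} and the relation between the couplings, this gives
\begin{align*}
-B_{N-1}(g_-)-B_{N+1}(g_+)&\le\langle u,H_{N-1}(g_-)u\rangle+\langle\Psi^+,H_{N+1}(g_+)\Psi^+\rangle\\
&\le2\|\nabla\Psi\|^2-2gV=2\langle\Psi,H_N(g)\Psi\rangle .
\end{align*}
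Take the infimum over $\Psi$.
\end{proof}

\begin{remark}
For $g_-=g_+$ and $w$ of positive type, the lemma is the familiar convexity of moment Lyapunov exponents. That case says little about a sequence that grows exponentially. Changing the couplings brings the three energies to a common scale.
\end{remark}

\section{Quantum Tunneling Between Many Wells}\label{sec:tunnel}

This section proves Lemma~\ref{lem:tunnel}. The lower bound on $\mu_N$ is shown in Subsection~\ref{sub:test} and the upper bound on $\sigma_N$ in Subsection~\ref{sub:energy}. We write $n=N-2$. Among the pairs $\alpha\ne(12)$, there are $2n$ that share a particle with $(12)$ and $\binom n2$ that do not. Within each class all terms of $\cT_\lambda$ are equal.

\subsection{The Test Function}\label{sub:test}
Put $f=|\widehat Q|/\sqrt{a_*}$ and $F=f*f$. Both functions decay rapidly, and $\int f^2=\int|q|^2f(q)^2dq=1$. Since $\widehat{Q^2}=(2\pi)^{-1}\widehat Q*\widehat Q$,
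\begin{equation}\label{eq:F}
\frac{\|F\|^2}{4\pi^2}\ge\frac{\|Q\|_4^4}{a_*^2}=\frac2{a_*}.
\end{equation}
We choose the normalized function
\[
\eta(P;p_3,\dots,p_N)=\frac{F(P)}{\|F\|}\prod_{l=3}^Nf(p_l).
\]
The mean of $1+h$ with respect to $\eta^2$ is at most $N+C$. By Jensen's inequality, $\int\log(1+h)\eta^2\le\log(N+C)$.

For $N\ge4$ we have
\[
\eta_{12}\,\eta_{34}=\frac1{\|F\|^2}\Big[F(p_1+p_2)f(p_1)f(p_2)\Big]\Big[F(p_3+p_4)f(p_3)f(p_4)\Big]\prod_{l\ge5}f(p_l)^2 .
\]
Each bracket has integral $\|F\|^2$ and finite second moments. Thus $\eta_{12}\eta_{34}\,dp$ has total mass $\|F\|^2$, and after normalization the mean of $1+|p|^2$ is at most $N+C$. We drop the pairs that share a particle with $(12)$. Jensen's inequality and \eqref{eq:F} then give
\[
\cT_1[\eta]\ge\binom n2\frac{\|F\|^2}{4\pi^2}\,\frac1{N+C}\ge\frac N{a_*}-C .
\]
For $N=2,3$ we use $\cT_1\ge0$. This proves the lower bound in Lemma~\ref{lem:tunnel}.

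\subsection{Energy Estimate}\label{sub:energy}
Let $\chi\ge0$ be a function of $n\ge3$ momenta $q_1,\dots,q_n$. Write $q_1=P/2+k$, $q_2=P/2-k$ and $Z=(q_3,\dots,q_n)$, and put
\[
S=|Z|^2,\qquad s=|q_1|^2+|q_2|^2=\tfrac12|P|^2+2|k|^2,\qquad T=S+s .
\]
A prime indicates that $k$ is replaced by $k'$, with $P$ and $Z$ unchanged. Define
\begin{equation}\label{eq:Y}
\begin{split}
\cY[\chi]&=\frac1{4\pi^2}\binom n2\int_0^\infty\!\!\int e^{-tS}\Big(\int e^{-ts}\chi\,dk\Big)^2dP\,dZ\,dt\\
&=\frac1{4\pi^2}\binom n2\int\frac{\chi\,\chi'}{S+s+s'}\,dk\,dk'\,dP\,dZ .
\end{split}
\end{equation}
The first expression shows that $\cY^{1/2}$ satisfies the triangle inequality.

Now let $\chi\in L^2$ be nonnegative and symmetric, and let $0<\eps\le\frac12$. Split $\chi=\chi_<+\chi_>$, where $\chi_<$ is the restriction to $\{s\le\eps S\}$. The two parts obey the following estimates.

\begin{proposition}\label{prop:low}
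We have $(1-\eps)\,\cY[\chi_<]\le n\,(a_*^{-1}+6\eps)\|\chi\|^2$.
\end{proposition}

\begin{proposition}\label{prop:high}
For $n\ge8$ we have $\cY[\chi_>]\le C\eps^{-1}\log n\,\|\chi\|^2$.
\end{proposition}

\begin{proof}[Conclusion of the proof of Lemma~\ref{lem:tunnel}]
Let $\eta\in\cA_N$ be normalized and $N\ge3$. By Lemma~\ref{lem:schur}, each term of $\cT_0[\eta]$ is at most $1/(4\sqrt n)$. Hence $\sigma_N$ is finite, and we may assume that $N$ is large. The $2n$ pairs that share a particle with $(12)$ contribute at most $\sqrt n/2$.

To treat the other pairs, put
\[
U_t(\widetilde P,P,Z)=\int e^{-ts}\,\eta(\widetilde P;P/2+k,P/2-k,Z)\,dk .
\]
Using $|p|^{-2}=\int_0^\infty e^{-t|p|^2}dt$, we see that their total contribution equals
\[
\frac1{4\pi^2}\binom n2\int_0^\infty\!\!\int e^{-tS}\,U_t(\widetilde P,P,Z)\,U_t(P,\widetilde P,Z)\,d\widetilde P\,dP\,dZ\,dt .
\]
By the Cauchy--Schwarz inequality this is at most $\int\cY[\eta(\widetilde P;\cdot)]\,d\widetilde P$. The two propositions and the triangle inequality give
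\[
\cY[\chi]\le\Big(\frac n{a_*}+Cn\eps+C\sqrt{\frac{n\log n}{\eps}}+C\,\frac{\log n}{\eps}\Big)\|\chi\|^2 .
\]
The choice $\eps=(\log n/n)^{1/3}$ yields $\sigma_N\le N/a_*+Cr_N$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:low}}
On the support of $\chi_<\chi_<'$, both $T$ and $T'$ lie in $[S,(1+\eps)S]$. Let $1_\rho$ be the indicator function of $[\rho,e\rho]$. On this support,
\[
\int_0^\infty1_\rho(T)\,1_\rho(T')\,\frac{d\rho}\rho=1-|\log(T/T')|\ge1-\eps .
\]
If in addition $T\le e\rho$, then $2|k|^2$ and $2|k'|^2$ are at most $e\eps\rho$. Hence $|k-k'|\le\Lambda_\rho$, where $\Lambda_\rho^2=6\eps\rho$. Moreover, $S+s+s'\ge\sqrt{TT'}$.

Define the symmetric function $\psi_\rho\in H^1((\R^2)^n)$ by $\widehat\psi_\rho=T^{-1/2}1_\rho(T)\chi\ge0$. The preceding bounds and $\chi_<\le\chi$ give
\[
(1-\eps)\,\cY[\chi_<]\le\int_0^\infty\binom n2\bigg[\frac1{4\pi^2}\int_{|k-k'|\le\Lambda_\rho}\widehat\psi_\rho\,\widehat\psi_\rho'\,dk\,dk'\,dP\,dZ\bigg]\frac{d\rho}\rho .
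\]
The bracket equals $\langle\psi_\rho,v_{\Lambda_\rho}(x_1-x_2)\psi_\rho\rangle$, with $v_\Lambda$ as in Lemma~\ref{lem:LL}. We have
\[
\|\nabla\psi_\rho\|^2=\|1_\rho(T)\chi\|^2,\qquad\|\psi_\rho\|^2\le\rho^{-1}\|1_\rho(T)\chi\|^2 .
\]
By Lemma~\ref{lem:LL}, the integrand is therefore at most $n(a_*^{-1}+6\eps)\|1_\rho(T)\chi\|^2$. Since $\int_0^\infty1_\rho(T)\,d\rho/\rho=1$, the proposition follows. \qed

\subsubsection{Proof of Proposition~\ref{prop:high}}
Let $z=\min\{|q_1|,|q_2|\}$ and introduce the weight
\[
m=\Big(\frac Tn+z^2\Big)\frac{s}{T^{3/2}} .
\]
From $2\chi\chi'\le\chi^2m/m'+\chi'^2m'/m$ and the symmetry of the kernel in \eqref{eq:Y},
\begin{equation}\label{eq:schurY}
\cY[\chi_>]\le\frac1{4\pi^2}\binom n2\int\chi^2\,mJ,\qquad J=\int_{s'>\eps S}\frac{dk'}{m'\,(S+s+s')} .
\end{equation}
Put $\nu=1/\log n$, so that $\nu<\frac12$ and $n^\nu=e$. On the domain of integration we have
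\[
\frac{T'}{s'}\le\frac2\eps,\qquad\frac{T'}n+z'^2\ge\Big(\frac{T'}n\Big)^\nu z'^{\,2-2\nu},\qquad S+s+s'\ge\max\{T',\,T+z'^2\}.
\]
Since $z'$ is one of the two numbers $|P/2\pm k'|$, it follows that
\[
J\le\frac{4e}\eps\int_{\R^2}\frac{dq}{|q|^{2-2\nu}(T+|q|^2)^{1/2+\nu}}
=\frac{4\pi e}{\eps\sqrt T}\int_0^\infty\frac{x^{\nu-1}\,dx}{(1+x)^{1/2+\nu}}
\le\frac{4\pi e\,(\log n+2)}{\eps\sqrt T}.
\]
As $z^2s\le2|q_1|^2|q_2|^2$, we obtain
\[
mJ\le\frac{C\log n}{\eps\,T^2}\Big(\frac Tn\big(|q_1|^2+|q_2|^2\big)+2|q_1|^2|q_2|^2\Big).
\]
Insert this into \eqref{eq:schurY}. By the symmetry of $\chi$, the factor $\binom n2$ can be replaced by a sum over all pairs. The proposition follows from
\[
\sum_{i<j}\Big(\frac Tn\big(|q_i|^2+|q_j|^2\big)+2|q_i|^2|q_j|^2\Big)\le2T^2 . \qed
\]

\section{Potentials of Finite Range}\label{sec:reduction}

In this section we prove Lemma~\ref{lem:reduction}. Throughout,
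\[
\lambda=e^{-\ell},\qquad M=e^{\ell/2},\qquad2\le N\le\ell^{7/5},
\]
and $o(1)$ refers to $\ell\to\infty$, uniformly in $N$. We first show that momenta with $h>M$ are irrelevant for $\mu_N$.

\subsection{A Momentum Cutoff}
Let $\cE^M$ be the functional $\cE$ with $\log(1+h)$ replaced by $\log(1+\min\{h,M\})$. Let $\mu_N^+$ be its supremum over normalized $\eta\in\cA_N$. Let $\mu_N^-$ be the supremum of $\cE$ over normalized $\eta\in\cA_N$ supported in $\{h\le M\}$. Then $\mu_N^-\le\mu_N\le\mu_N^+$.

\begin{proposition}\label{prop:cutoff}
We have $\mu_N^+-\mu_N^-=o(1)$.
\end{proposition}

\begin{proof}
Let $\vartheta(h)$ be $0$ for $\log h\le\ell/4$ and $\pi/2$ for $\log h\ge\ell/2$, and affine in $\log h$ in between. For normalized $\eta\in\cA_N$ put $\eta'=\eta\cos\vartheta$ and $\eta''=\eta\sin\vartheta$. Then
\[
\cE^M[\eta]-\cE^M[\eta']-\cE^M[\eta'']
=\frac1{4\pi^2}\sum_{\alpha\ne(12)}\int\frac{\eta_{12}\,\eta_\alpha}{1+|p|^2}\Big(1-\cos\big(\vartheta(h_{12})-\vartheta(h_\alpha)\big)\Big)dp .
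\]
Put $L=\ell^{1/4}$. Where $|\log(h_{12}/h_\alpha)|\le L$, the last factor is at most $2\pi^2L^2/\ell^2$. Elsewhere it is at most $1$, and we use the second bound of Lemma~\ref{lem:schur}. Since $\sigma_N\le CN$, the right-hand side is at most
\[
\Delta_\ell=C\ell^{7/5}L^2\ell^{-2}+C\ell^{14/5}e^{-L/4}=o(1).
\]
By definition, $\cE^M[\eta']\le\mu_N^-\|\eta'\|^2$. Lemma~\ref{lem:tunnel} gives $\sigma_N-\mu_N\le Cr_N=o(\ell)$. Hence, for large $\ell$,
\[
\cE^M[\eta'']\le\Big(\sigma_N-\frac\ell{32\pi}\Big)\|\eta''\|^2\le(\mu_N-1)\|\eta''\|^2 .
\]
Thus $\mu_N^+\le\max\{\mu_N^-,\mu_N-1\}+\Delta_\ell$. Because $\mu_N^+\ge\mu_N$, the maximum equals $\mu_N^-$ as soon as $\Delta_\ell<1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduction}}
Consider square integrable functions $\xi(r,y,x_3,\dots,x_N)$ that are even in $r$ and symmetric in $x_3,\dots,x_N$. The operator
\[
(A\psi)(r,y,x_3,\dots,x_N)=\binom N2^{1/2}w(r)^{1/2}\,\psi(y+r/2,y-r/2,x_3,\dots,x_N)
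\]
maps symmetric $\psi$ to such functions, and $A^*A=W$. Its adjoint is given by $A^*\xi=\binom N2^{-1/2}\sum_\alpha F_\alpha$, where
\[
F_{ij}=w(x_i-x_j)^{1/2}\,\xi\Big(x_i-x_j,\frac{x_i+x_j}2,(x_l)_{l\ne i,j}\Big).
\]
Consequently,
\begin{equation}\label{eq:kappa}
\kappa_N(\lambda)=\|AG_\lambda A^*\|=\sup_{\|\xi\|=1}\ \sum_\alpha\langle F_{12},G_\lambda F_\alpha\rangle .
\end{equation}
The state that belongs to $\xi$ is $\sum_\alpha G_\lambda F_\alpha$, a sum of Green functions with one source in each well.

Let $\widetilde\xi(r,P,Z)$ be the Fourier transform of $\xi$ in all variables except $r$. Then
\begin{equation}\label{eq:Fhat}
\widehat F_\alpha(p)=\frac1{2\pi}\int e^{-ik_\alpha\cdot r}\,w(r)^{1/2}\,\widetilde\xi(r,P_\alpha,Z_\alpha)\,dr .
\end{equation}
We will use the dilation $\eta^\lambda=\lambda^{-(N-1)/2}\eta(\cdot/\sqrt\lambda)$. It preserves the norm, and $\cT_\lambda[\eta^\lambda]=\cT_1[\eta]$. The functions $\beta,\beta_0$ and the constant $c_w$ are those of Lemma~\ref{lem:bessel}. Their expansions are applied only to arguments in $[\lambda,\lambda(1+M)]$, and so they hold uniformly.

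\medskip
\noindent\textbf{Upper bound.}
Given a normalized $\xi$, define $\eta\in\cA_N$ by
\[
\eta^\lambda(P;Z)=\|\widetilde\xi(\cdot,P,Z)\|_{L^2(dr)} .
\]
By \eqref{eq:Fhat} and $\int w=1$ we have $|\widehat F_\alpha|\le(2\pi)^{-1}\eta^\lambda_\alpha$. So the terms of \eqref{eq:kappa} with $\alpha\ne(12)$ add up to at most $\cT_1[\eta]$ in absolute value.

For fixed $(P,Z)$, the operator $G_\lambda$ acts in $r$ as $(-2\Delta_r+\lambda+h)^{-1}$. Since $\beta$ is nonincreasing,
\[
\langle F_{12},G_\lambda F_{12}\rangle\le\int\beta\big(\lambda(1+h)\big)\,\eta^2\le\int\beta\big(\lambda(1+\min\{h,M\})\big)\,\eta^2 .
\]
Lemma~\ref{lem:bessel} now gives
\[
\kappa_N(\lambda)\le\frac\ell{8\pi}+c_w+\mu_N^++o(1).
\]

\medskip
\noindent\textbf{Lower bound.}
Let $\eta\in\cA_N$ be normalized and supported in $\{h\le M\}$. Choose $\widetilde\xi=w(r)^{1/2}\eta^\lambda(P;Z)$. Then
\[
\langle F_{12},G_\lambda F_{12}\rangle=\int\beta_0\big(\lambda(1+h)\big)\,\eta^2=\frac\ell{8\pi}+c_w-\frac1{8\pi}\int\log(1+h)\,\eta^2+o(1).
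\]
By \eqref{eq:Fhat} we have $\widehat F_\alpha=(2\pi)^{-1}\omega(k_\alpha)\,\eta^\lambda_\alpha$, where
\[
\omega(k)=\int w(r)\cos(k\cdot r)\,dr\ge1-C|k|^2 .
\]
Let $\alpha\ne(12)$, and pick $i\in\{1,2\}$ that does not belong to $\alpha$. On the support of $\eta^\lambda_{12}\eta^\lambda_\alpha$ we have $|p_i|^2\le h_\alpha\le\lambda M$ and $|P_{12}|^2\le2\lambda M$. Hence $|k_{12}|^2=|P_{12}/2-p_i|^2\le C\lambda M$, and likewise $|k_\alpha|^2\le C\lambda M$. The terms with $\alpha\ne(12)$ therefore add up to at least
\[
(1-C\lambda M)\,\cT_1[\eta]\ge\cT_1[\eta]-CNe^{-\ell/2}.
\]
Taking the supremum over $\eta$, we get
\[
\kappa_N(\lambda)\ge\frac\ell{8\pi}+c_w+\mu_N^-+o(1).
\]
The two bounds and Proposition~\ref{prop:cutoff} prove the lemma. \qed

\section{Auxiliary Estimates}\label{sec:aux}

We prove the two inequalities that were used in Sections~\ref{sec:tunnel} and \ref{sec:reduction}.

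\begin{lemma}[Tunneling Between Two Wells]\label{lem:schur}
Let $N\ge3$, $\eta\in\cA_N$ and $L\ge0$. For distinct pairs $\alpha,\alpha'$,
\[
\int\frac{\eta_\alpha\eta_{\alpha'}}{|p|^2}\,dp\le\frac{\pi^2}{\sqrt{N-2}}\|\eta\|^2,
\qquad
\int_{h_{\alpha'}\ge e^Lh_\alpha}\frac{\eta_\alpha\eta_{\alpha'}}{|p|^2}\,dp\le\sqrt2\,\pi^2e^{-L/4}\|\eta\|^2 .
\]
\end{lemma}

\begin{proof}
Pick $i\in\alpha\setminus\alpha'$ and $j\in\alpha'\setminus\alpha$. By the Cauchy--Schwarz inequality, the first integral is at most $(I\,I')^{1/2}$, where
\[
I=\int\eta_\alpha^2\,\frac{|p_j|}{|p_i|\,|p|^2}\,dp,\qquad I'=\int\eta_{\alpha'}^2\,\frac{|p_i|}{|p_j|\,|p|^2}\,dp .
\]
In $I$ we use the variables $(P_\alpha,Z_\alpha,p_i)$, the bound $|p|^2\ge|p_i|^2+|Z_\alpha|^2$ and the identity
\begin{equation}\label{eq:int}
\int_{\R^2}\frac{dq}{|q|\,(|q|^2+c^2)}=\frac{\pi^2}{c},\qquad c>0 .
\end{equation}
This gives $I\le\pi^2\int\eta^2|p_j|/|Z|$, where $p_j$ is a component of $Z$. The moduli of the components of $Z$ add up to at most $\sqrt{N-2}\,|Z|$. By the symmetry of $\eta$ we get $I\le\pi^2(N-2)^{-1/2}\|\eta\|^2$. The same bound holds for $I'$.

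On the set $\{h_{\alpha'}\ge e^Lh_\alpha\}$ we have $|p|^2\ge\frac12(|p_i|^2+e^Lh_\alpha)$, because $|p|^2\ge h_{\alpha'}$. Also $|p_j|^2\le h_\alpha$. By \eqref{eq:int}, the part of $I$ over this set is at most $2\pi^2e^{-L/2}\|\eta\|^2$. Together with $I'\le\pi^2\|\eta\|^2$, this gives the second bound.
\end{proof}

\begin{lemma}[Mean-Field Bound]\label{lem:LL}
For $\Lambda>0$ let $v_\Lambda(x)=(2\pi)^{-2}\int_{|q|\le\Lambda}e^{iq\cdot x}dq$. If $n\ge3$ and $\psi\in H^1((\R^2)^n)$ is symmetric, then
\[
\binom n2\langle\psi,v_\Lambda(x_1-x_2)\psi\rangle\le\frac n{a_*}\|\nabla\psi\|^2+n\Lambda^2\|\psi\|^2 .
\]
\end{lemma}

\begin{proof}
For real $U\in L^2(\R^2)$ and $\phi\in H^1(\R^2)$, inequality \eqref{eq:GN} implies
\begin{equation}\label{eq:keller}
\int U|\phi|^2\le\|U\|_2\|\phi\|_4^2\le\|\nabla\phi\|_2^2+\frac{\|U\|_2^2}{2a_*}\|\phi\|_2^2 .
\end{equation}
The function $v=v_\Lambda$ is real and even, with $v*v=v$ and $v(0)=\Lambda^2/(4\pi)$. Fix $x_2,\dots,x_n$ and put
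\[
U(x_1)=\frac{a_*}{n-2}\sum_{j\ge2}v(x_1-x_j),\qquad\text{so that}\qquad\|U\|_2^2=\frac{a_*^2}{(n-2)^2}\sum_{j,l\ge2}v(x_j-x_l).
\]
Apply \eqref{eq:keller} in the variable $x_1$ and integrate over the others. With $\omega=\langle\psi,v(x_1-x_2)\psi\rangle$, the symmetry of $\psi$ gives
\[
\frac{a_*(n-1)}{n-2}\,\omega\le\frac1n\|\nabla\psi\|^2+\frac{a_*(n-1)}{2(n-2)}\,\omega+\frac{a_*(n-1)}{2(n-2)^2}\,v(0)\|\psi\|^2 .
\]
Collect the terms with $\omega$ and multiply by $n(n-2)/a_*$. The result is
\[
\binom n2\omega\le\frac{n-2}{a_*}\|\nabla\psi\|^2+\frac{n(n-1)}{2(n-2)}\,\frac{\Lambda^2}{4\pi}\|\psi\|^2 ,
\]
which implies the claim.
\end{proof}

\appendix

\section{On the Two-Particle Green Function}\label{app}

The following expansion is classical \cite{Simon}. We include the proof to fix the constants.

\begin{lemma}\label{lem:bessel}
Let $D_\lambda=w^{1/2}(-2\Delta+\lambda)^{-1}w^{1/2}$ on $L^2(\R^2)$. Put $\beta(\lambda)=\|D_\lambda\|$ and $\beta_0(\lambda)=\langle w^{1/2},D_\lambda w^{1/2}\rangle$. Then $\beta$ is nonincreasing. There is a constant $c_w$ such that, as $\lambda\to0$, both $\beta(\lambda)$ and $\beta_0(\lambda)$ equal
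\[
\frac1{8\pi}\log\frac1\lambda+c_w+o(1).
\]
\end{lemma}

\begin{proof}
The operator $D_\lambda$ is nonnegative and decreasing in $\lambda$. The resolvent has the kernel $(4\pi)^{-1}K_0(\sqrt{\lambda/2}\,|x-y|)$, where $K_0$ is the modified Bessel function. As $z\to0$ we have $K_0(z)=-\log(z/2)-\gamma+o(1)$, with Euler's constant $\gamma$.

Put $t=(8\pi)^{-1}\log(1/\lambda)$, and let $\Pi$ be the projection onto the unit vector $w^{1/2}$. Since $w$ is bounded and has compact support, $D_\lambda=t\,\Pi+D+o(1)$ in Hilbert--Schmidt norm. Here $D$ has the kernel
\[
-\frac1{4\pi}\,w(x)^{1/2}\Big(\log\frac{|x-y|}{\sqrt8}+\gamma\Big)w(y)^{1/2}.
\]
This proves the statement for $\beta_0$, with $c_w=\langle w^{1/2},Dw^{1/2}\rangle$.

Clearly $\beta\ge\beta_0$. For a unit vector $\phi$ with $\|(1-\Pi)\phi\|=s$ and for large $t$,
\[
\langle\phi,(t\,\Pi+D)\phi\rangle\le t+c_w+2\|D\|s-(t-2\|D\|)s^2\le t+c_w+O(t^{-1}).
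\]
This proves the statement for $\beta$.
\end{proof}

\end{document}
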